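\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sob}{\mathrm{W}^{1,p}}
\newcommand{\Wh}{W_{\mathrm{hom}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mdiv}{div}

\title{A relaxation formula for planar elastic energies\\ with a determinant constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the elastic energy $I(f)=\int_\Omega W(Df)\,dx$ of a planar body, where $W(F)$ is comparable to $|F|^p+h(\det F)$, $p\ge2$, and $h$ is either a convex function that blows up at $0$ or the incompressibility constraint. We prove that the weakly lower semicontinuous envelope of $I$ is $\int_\Omega QW(Df)\,dx$, with $QW$ the quasiconvex envelope of $W$. Hence quasiconvexity is necessary and sufficient for lower semicontinuity, and it implies the existence of minimizers. This solves the first of Ball's open problems in elasticity for such energies in the plane. The same proof gives the periodic homogenization formula.
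\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded open set and $p\ge2$. We are interested in the functional
$$I(f)=\int_\Omega W(Df)\,dx,\qquad f\in\Sob(\Omega;\R^2),$$
whose density $W:\R^{2\times2}\to[0,+\infty]$ satisfies, for some constant $C_0$,
\begin{equation}\label{growth}
C_0^{-1}V(F)-C_0\le W(F)\le C_0V(F),\qquad V(F):=1+|F|^p+h(\det F),
\end{equation}
and is continuous on $\{V<\infty\}$. The function $h$ is of one of two kinds:
\begin{itemize}
\item[(C)] (compressible case) $h$ is convex, nonnegative and finite on $(0,\infty)$, $h(t)\to\infty$ as $t\downarrow0$, and $h=+\infty$ on $(-\infty,0]$;
\item[(I)] (incompressible case) $h(1)=0$ and $h=+\infty$ elsewhere.
\end{itemize}
This is the growth of neo-Hookean materials. In both cases, a deformation with finite energy has positive Jacobian almost everywhere.

The direct method requires $I$ to be weakly lower semicontinuous. When it is not, one studies the relaxation
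$$\overline I(f)=\inf\Big\{\liminf_{j\to\infty}I(f_j):\ f_j\rightharpoonup f\text{ in }\Sob\Big\}.$$
For finite densities with growth of order $p$, the theory is complete. By the work of Morrey~\cite{Mor}, Acerbi and Fusco~\cite{AF} and Dacorogna~\cite{Dac}, $\overline I$ is the integral of
$$QW(F)=\inf\Big\{\int_{(0,1)^2}W(F+D\varphi)\,dx:\ \varphi\in \mathrm C^\infty_c((0,1)^2;\R^2)\Big\},$$
and $I$ is lower semicontinuous exactly when $W$ is \emph{quasiconvex}, i.e.\ $W=QW$. This growth is incompatible with~\eqref{growth}. Ball~\cite{B77} obtained minimizers for densities that blow up as $\det F\to0$ under the stronger assumption of polyconvexity. To do so under quasiconvexity is Problem~1 of his list~\cite{B02}; see also the survey~\cite{BK17}.

The closest earlier result is due to Conti and Dolzmann~\cite{CD}. For the same type of growth, in any dimension and with an additional structure condition on $h$, they prove the upper bound $\overline I(f)\le\int_\Omega QW(Df)$. They obtain equality when $QW$ is polyconvex. In the plane, lower semicontinuity has been characterized by variants of quasiconvexity along uniformly bi-Lipschitz sequences~\cite{BK} and uniformly quasiconformal sequences~\cite{BKa}, and it has been proved under a stronger notion of quasiconvexity, tested with principal maps~\cite{AFGKK}. For exponents below the dimension, orientation-preserving Young measures are described in~\cite{KRW} by convex integration, a tool that is not available for $p\ge2$. In homogenization, the theorem of Braides~\cite{Br} and M\"uller~\cite{M87} has likewise resisted the determinant constraint; there are results for small strains~\cite{NS} and upper bounds~\cite{RS}.

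Does the formula $\overline I(f)=\int_\Omega QW(Df)$ hold under~\eqref{growth} alone? The classical argument for the lower bound has three steps:
\begin{enumerate}
\item reduce, by blow-up~\cite{FM}, to a sequence $f_j$ that tends to a linear map $F$ on a square;
\item modify $f_j$ near the boundary of the square so that it agrees there with $F$, at a small cost in energy;
\item use the modified map as a test function in the definition of $QW(F)$.
\end{enumerate}
The second step is usually a convex combination of $f_j$ and $F$, which destroys the sign of the Jacobian. One could instead keep $f_j$ on a grid of lines and extend it to each cell, as is done for the approximation of Sobolev homeomorphisms in~\cite{HP}. This too fails as soon as the Jacobian has to be controlled.

\begin{ex}
Let $P_\eps$ be a unit square with a rectangle $R_\eps$ of length $1$ and width $\eps$ attached along a short side. Let $g:[0,1]^2\to P_\eps$ be a Lipschitz homeomorphism with constant Jacobian and constant speed on the boundary. The preimages of the cross-sections in the middle half of $R_\eps$ join boundary points at distance at least $c>0$. By the coarea formula, $\int_{g^{-1}(R_\eps)}|Dg|\ge c/2$. Since $|g^{-1}(R_\eps)|\le\eps$, H\"older's inequality gives $\int|Dg|^p\ge (c/2)^p\eps^{1-p}$, although the boundary values are uniformly Lipschitz.
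\end{ex}

Our way out has a parallel in a different relaxation problem. To compute the relaxed elastica energy of a scalar function, Masnou and Nardi~\cite{MN} replace its level lines by a nested family of curves that do not cross and that may run twice along ``ghost'' arcs. They then select and separate some of these curves, and rebuild a function from them. We use none of their theorems, but we follow them in using nested curves. First, the preimages under $f_j$ of the lines of a grid \emph{in the target} are replaced by polygonal curves that do not cross. Next, each of the resulting polygons, however intricate, is traversed by a single curve that runs twice along a ghost tree. This splits it into two ribbons, each swept by nested chords. Finally, the chords are redrawn as nested arches of comparable lengths, so that the area between two arches is comparable to their spacing. The Jacobian can then be prescribed exactly, while the gradient stays below the maximal function of $Df_j$.

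We will show in Theorem~\ref{main} that, for every $f\in\Sob(\Omega;\R^2)$,
$$\overline I(f)=\int_\Omega QW(Df)\,dx.$$
In particular, $I$ is weakly lower semicontinuous if and only if $W$ is quasiconvex, and the mixed boundary value problem then has a solution (Corollary~\ref{exist}). No injectivity or distortion bound is assumed, and $h$ may blow up at any rate. The formula is a special case of Theorem~\ref{hom}, which identifies the $\Gamma$-limit of $\int_\Omega W(x/\eps,Df)\,dx$ for periodic $W$. These three statements are the contribution of the paper. The extension, gluing and approximation statements that precede them are tools, proved here so that the text is self-contained.

The argument is two-dimensional and uses both sides of~\eqref{growth}. It says nothing about Ball's problem in $\R^3$, nor about densities of other growth, such as those containing $|F|^2/\det F$.

Section~\ref{prelim} collects notations and two elementary lemmas. In Section~\ref{fill} we fill a polygon with nested curves, in Section~\ref{cover} we cover the preimage of a grid, and in Section~\ref{connect} we pass from Sobolev maps to test functions. The formula is proved in Section~\ref{formula} and applied to the minimum problem in Section~\ref{minimum}.

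\section{Notations and preliminaries}\label{prelim}

We write $|E|$ for the Lebesgue measure, $Q_t=(-t,t)^2$, $J=\det Df$, and $\mathcal M$ for the Hardy--Littlewood maximal operator, functions being extended by zero. The notation $a\simeq b$ means $a/C\le b\le Ca$. A \emph{polygon} is a closed polygonal Jordan domain. A map is \emph{PL} if it is continuous and affine on the triangles of a locally finite triangulation. A triangulation is \emph{$\theta$-regular} if all its angles are at least $\theta$; neighbouring triangles then have comparable sizes. Up to the end of Section~\ref{fill}, Jacobians of PL maps are taken in absolute value.

We use the following classical facts~\cite{VG}, \cite[Chapter 5]{FG}. If $f\in \mathrm W^{1,2}(\Omega_0;\R^2)$ and $J>0$ a.e., then $f$ has a continuous representative, which is differentiable a.e. Moreover, for every open $U\Subset\Omega_0$ and every Borel subset $E$ of a component of $\R^2\setminus f(\partial U)$,
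\begin{equation}\label{degree}
\int_{U\cap f^{-1}(E)}J\,dx=\deg(f,U,E)\,|E|.
\end{equation}
Thus the degree is at least $1$ at every point of $f(U)\setminus f(\partial U)$, and $f(U)$ lies in the convex hull of $f(\partial U)$. Integrating over circles contained in $\Omega_0$, we get
\begin{equation}\label{osc}
\diam f(B(x,r))\le\frac1r\int_{B(x,2r)}|Df|,\qquad
\big(\diam f(B(x,r))\big)^2\log\frac{r'}r\le2\pi\int_{B(x,r')}|Df|^2\quad(r<r').
\end{equation}

Suppose that $Y$ is a bounded connected open set, disjoint from $f(\partial U)$, on which the degree equals $1$, and let $X=U\cap f^{-1}(Y)$. We then say that $f:X\to Y$ \emph{has degree one}. Such a map is proper and onto. Its fibres are connected, since a splitting of a fibre into two compact sets would give a degree at least $2$. A closed surjection with connected fibres has the further property that \emph{the preimage of every connected set is connected}.

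Let $\rho>0$ be $1$-Lipschitz on an open set $Y$, with $\rho\le\dist(\cdot,\partial Y)$. The \emph{Whitney squares} of $\rho$ are the maximal dyadic squares $Q\subset Y$ whose side $l$ satisfies $10\,l\le\min_Q\rho$. They tile $Y$, we have $\rho\le23\,l$ on $Q$, and touching squares have sides in ratio at most $2$. Joining the centre of each square to all the vertices on its boundary gives the \emph{Whitney triangulation}, made of right isosceles triangles.

A \emph{flux} on a triangulation is an antisymmetric function $q(T,T')$ of the pairs of triangles sharing an edge. We set $\mdiv q(T)=\sum_{T'}q(T,T')$. The next lemma is a PL form of Moser's argument~\cite{Mos}; similar exchanges of mass appear in~\cite{RY}.

\begin{lemma}\label{transport}
Consider a $\theta$-regular triangulation of a polygon or of an open set. Let $\mu,\nu$ be measures whose densities are constant on each triangle and lie in $[1/N,N]$. Assume that $\mu(T)-\nu(T)=\mdiv q(T)$ with $|q(T,T')|\le N|T|$. Then there is a PL self-homeomorphism $\Psi$ with $\Psi_\#\mu=\nu$ and $|D\Psi^{\pm1}|\le C=C(\theta,N)$. It fixes pointwise the boundary edges and the edges across which $q=0$, it moves each point through at most $C$ triangles, and
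\begin{equation}\label{small}
\int_T|D\Psi-\Id|\le C\sum|q(T',T'')|,
\end{equation}
where the sum runs over the pairs at combinatorial distance at most $C$ from $T$.
\end{lemma}

\begin{proof}
Take two adjacent triangles, rescaled to unit size, with masses $m,m'\simeq1$. Let $[a,a']$ be their common edge, $o$ its midpoint, and $z,z'$ the opposite vertices. For $0<\alpha<m+m'$, let $\chi_\alpha$ be affine on the four triangles with vertex $o$ and send $z,z',a,a',o$ to
$$(0,0),\quad(m+m',0),\quad(\tfrac{m+m'}2,1),\quad(\tfrac{m+m'}2,-1),\quad(\alpha,0).$$
Its boundary values do not depend on $\alpha$. It carries the measure with uniformly spread masses $\alpha$ and $m+m'-\alpha$ to the Lebesgue measure. Hence $\chi_{m-s}^{-1}\circ\chi_m$ transfers a mass $s$ from one triangle to the other, and fixes the boundary of their union. As long as the masses stay $\simeq1$, this move is uniformly bi-Lipschitz and its gradient is within $C|s|$ of $\Id$ in $\mathrm L^1$.

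Colour the interior edges with five colours so that the edges of a triangle have distinct colours. Colour after colour, perform simultaneously the moves with $s=q/n$, and repeat this round $n$ times. After $j$ rounds the measure is $\mu+\frac jn(\nu-\mu)$. If $n\ge6N^2$, all intermediate densities stay in $[\frac1{2N},2N]$. The composition of these $5n$ maps has the stated properties.
\end{proof}

\begin{defi}
A polygon is \emph{$L$-round} if, for some point $o$, it is contained in $B(o,L)$ and is star-shaped with respect to every point of $B(o,1/L)$.
\end{defi}

The gauge function of such a polygon, centred at $o$, is $L$-Lipschitz, and the radial projection of its boundary on the unit circle is $C(L)$-bi-Lipschitz. We need the following simple PL case of the area-preserving Schoenflies problem studied by Prasolov~\cite{P}.

\begin{lemma}\label{round}
Let $P,P'$ be $L$-round, and let $\phi:\partial P\to\partial P'$ be a PL homeomorphism with speed in $[1/L,L]$. Then $\phi$ extends to a PL homeomorphism $g:P\to P'$ with constant Jacobian and $|Dg^{\pm1}|\le C(L)$.
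\end{lemma}

\begin{proof}
Put both centres at the origin. Let $B$ be a power of $2$, large in terms of $L$. For a sufficiently large power $M$ of $2$, choose points $w_k$, $k\in\Z/M\Z$, in cyclic order on $\partial P$ and with gaps $\simeq1/M$. We may require that they include the vertices of $P$, the break points of $\phi$ and the preimages of the vertices of $P'$. For $1\le2^j\le M/(2B)$ set
$$w_{j,k}=\big(1-B(2^j-1)/M\big)\,w_{2^jk}.$$
Between the layers $j$ and $j+1$, take the triangles
$$(w_{j,2k},w_{j,2k+1},w_{j+1,k}),\quad(w_{j+1,k},w_{j,2k+1},w_{j+1,k+1}),\quad(w_{j,2k+1},w_{j,2k+2},w_{j+1,k+1}),$$
and join the last layer, which has $2B$ points, to the origin.

Put $l=2^j/M$. The first and third triangles have a radial side of length $\simeq Bl$, and their remaining vertex is at distance $\simeq l$ from that ray. The gauge at $w_{j,2k+1}$ exceeds the gauge on $[w_{j+1,k},w_{j+1,k+1}]$ by at least $(B-C)l\ge l$. We therefore have a $\theta(L)$-regular triangulation of $P$, with triangles of size $\simeq l$ in layer $j$. The points $\phi(w_k)$ give an isomorphic triangulation of $P'$ with the same properties. The simplicial map $G:P\to P'$ extends $\phi$ and is $C(L)$-bi-Lipschitz.

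Link each first and third triangle to the middle one, each middle one to its neighbour across its inner side, and the central triangles in a path. This is a spanning tree of the set of triangles. Cutting a link at $T$ detaches a set of area at most $C|T|$. So the difference of $\mu=\frac{|P'|}{|P|}\,dx$ and $\nu=|\det DG|\,dx$ is the divergence of a flux on this tree, bounded by $C|T|$. Take $g=G\circ\Psi$, with $\Psi$ given by Lemma~\ref{transport}.
\end{proof}

\section{A relaxation formula for $I$}

\subsection{Filling a polygon with nested curves}\label{fill}

Let $\mathsf T$ be a plane tree with $n\ge1$ edges and degrees at most $3$. Let $c:\R/2n\Z\to\mathsf T$ be its contour, which runs twice along each edge at unit speed.

\begin{defi}
The \emph{ribbon} of $\mathsf T$ is the disc obtained from $(\R/2n\Z)\times[0,1]$ by identifying $(s,1)$ and $(s',1)$ whenever $c(s)=c(s')$. The segments $\{s\}\times[0,1]$ with $s$ an integer are its \emph{rungs}. The two unit squares glued along an edge $e$ form the \emph{band} of $e$, a copy of $[0,1]\times[0,2]$.
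\end{defi}

The constant in the next lemma depends neither on the tree nor on the weights. The layout in Step~2 is in the spirit of rectilinear cartograms~\cite{Alam}, where areas are prescribed but gradients play no role.

\begin{lemma}\label{ribbon}
Let $a$ be a function on the ribbon that equals a constant $a_e>0$ on each band, with $\int_0^{2n}a\,ds=1$. Let $P$ be $L$-round, and let $\phi:\R/2n\Z\to\partial P$ be a PL homeomorphism with $a/L\le|\phi'|\le L$. Then $\phi$ extends to a PL homeomorphism $g$ from the ribbon onto $P$, with Jacobian $|P|\,a$ and $|Dg|\le C(L)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{round} we may assume that $P$ is a square of unit area.

\smallskip\noindent{\bf Step 1: A collar that makes the boundary speed comparable to $a$.}
The annulus between $[-1,1]^2$ and the square with vertices $(\pm d,0),(0,\pm d)$, where $d=2-\sqrt2$, splits into eight triangles of equal area $\sqrt2-1$, each having one side on one of the two squares. After scaling, this gives a simplicial map $\chi$ with Jacobian $1$ from a flat cylinder $(\R/\Z)\times[0,\xi_0]$ onto a neighbourhood of $\partial P$ in $P$. It sends the horizontal circles to convex polygons that surround the inner square. Hence it sends any PL graph with small enough slope to the boundary of a $C$-round polygon.

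Write $\phi(s)=\chi(\Sigma(s),0)$, where $\Sigma$ is increasing (reflect $\chi$ if needed), $\Sigma(s+2n)=\Sigma(s)+1$ and $|\Sigma(0)|\le1/2$. Put $m(s)=\int_0^sa$ and $\Xi=m\circ\Sigma^{-1}$. Then $|m-\Sigma|\le2$, $\Sigma'\le C$ and $0<\Xi'\le C$. For a small $\eps=\eps(L)$, define
$$\sigma=\Sigma(s)+t/\eps,\qquad\xi=\eps\big(\Xi(\sigma)-m(s)\big).$$
This is a PL homeomorphism from $\{t\ge0\}$ onto $\{\xi\ge0\}$, compatible with the periods. Its gradient is bounded by $C(L)$, and $d\sigma\wedge d\xi=a\,ds\wedge dt$.

Let $\tau(s)=\eps(3+m(s)-\Sigma(s))\in[\eps,5\eps]$. On the collar $\{t\le\tau(s)\}$ we set $g=\chi(\sigma,\xi)$. The curve $t=\tau(s)$ corresponds to $\sigma=3+m(s)$ and $\xi=\eps(\Xi(\sigma)-\sigma+3)$, a graph of slope at most $C\eps$. So $g$ maps it, with speed $\simeq a$, onto the boundary of a $C$-round polygon $P_1$.

Let $B_e$ be the part of the band of $e$ outside the collar. It is $C$-round, because $|\tau'|\le C\eps$. Put $m_e=a_e|B_e|\simeq a_e$. Then $\sum m_e=|P_1|\in[\frac12,1]$.

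\smallskip\noindent{\bf Step 2: Nested arches.}
Root the tree at a leaf, which we may take to be $c(0)$. Choose widths $\beta_e\in[m_e/6,m_e/2]$, and let $x(s)=\int_0^s\beta$ and $\omega=x(2n)\in[\frac16,1]$. For an edge $e$, let $d_e$ be the sum of the widths of the edges between $e$ and the root, so that $d_e+\beta_e\le\frac12$. The two passages of the contour along $e$ correspond, through $x$, to intervals $[x_e,x_e+\beta_e]$ and $[x_e'-\beta_e,x_e']$. Set
$$R_e=[x_e,x_e']\times[0,1-d_e],\qquad R_e^-=[x_e+\beta_e,x_e'-\beta_e]\times[0,1-d_e-\beta_e].$$
The rectangle $R_e^-$ is the union of the rectangles $R_{e'}$ of the children of $e$, and it is a segment if $e$ has no child. Hence the arches $\overline{R_e\setminus R_e^-}$ tile $R=[0,\omega]\times[0,1]$. The arch of $e$ has area $\beta_e\lambda_e$, where
$$\lambda_e=x_e'-x_e+2(1-d_e-\beta_e)\in[1,3]$$
depends continuously on the widths. By Brouwer's theorem, applied to $(\beta_e)\mapsto(m_e/(2\lambda_e))$, we can choose the widths so that $\beta_e\lambda_e=m_e/2$ for every $e$.

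The arch is swept by nested curves made of three segments, at depths $u\beta_e$, $0\le u\le1$, from the left, top and right sides of $R_e$. Parametrize each of them by arc length from its midpoint. This gives a PL map onto the arch from a $C$-round trapezoid of height $1$ and area $\lambda_e$. Its Jacobian is $\beta_e$ and its gradient is bounded.

\smallskip\noindent{\bf Step 3: Mapping the bands to the arches.}
Send the root to the midpoint of the top of $R$. Send any other vertex, with parent edge $e$, to a point of the top of $R_e^-$: the common corner of the rectangles of the children if there are two, and the midpoint otherwise. Map $(s,\tau(s))$ to $(x(s),0)$. Map the remaining part of the rung at $s$, at constant speed, to the path that rises vertically from $(x(s),0)$ and then runs horizontally to the image of $c(s)$. This path has length between $\frac12$ and $2$. The rung of the root is cut open, and its two copies cover the left, top and right sides of $R$.

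Read in the trapezoid, these data form a PL homeomorphism on $\partial B_e$ with speed $\simeq1$. Extend it by Lemma~\ref{round}. The resulting map from $B_e$ to the arch has bounded gradient and Jacobian $\beta_e\lambda_e/|B_e|=a_e/2$.

It remains to close the cut. Take a fixed triangle and divide its base into four equal parts. Mapping the four subtriangles affinely onto the four triangles that join the centre of $P$ to its sides, we get a map onto $P$ with constant Jacobian, which only identifies the two lateral sides. By Lemma~\ref{round}, map $R$ onto the triangle so that the base and the two copies of the root rung go at constant speed to the three sides. The composition is a homeomorphism from $\bigcup B_e$ onto $P$, with boundary speed $\simeq a$. A last use of Lemma~\ref{round}, from $P$ to $P_1$, makes its boundary values agree with those of Step~1. Its Jacobian is a constant multiple of $a$, and the constant is $1$ because $\sum m_e=|P_1|$.
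\end{proof}

\begin{prop}\label{extension}
Let $U$ be a polygon with a $\theta$-regular triangulation, and let $P$ be $L$-round. Let $\phi:\partial U\to\partial P$ be a homeomorphism with constant speed on each edge. Assume that
$$\operatorname{length}\phi(e)\ge\frac{|T|}{L\,|U|}$$
for each boundary edge $e$ of a triangle $T$, and that $\operatorname{length}\phi(e_0)\ge1/L$ for some boundary edge $e_0$. Then $\phi$ extends to a PL homeomorphism $g:U\to P$ with constant Jacobian and
$$|Dg|\le C(\theta,L)/\diam T\qquad\text{on each triangle }T.$$
\end{prop}

\begin{proof}
The \emph{normalized metric} on $U$ is the one that makes every triangle equilateral with unit side.

\smallskip\noindent{\bf Step 1: Two trees.}
Let $\mathsf S$ be a spanning tree of the graph of edges that contains all the boundary edges but $e_0$. By planar duality, the interior edges not in $\mathsf S$ link the triangles in a tree.

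Cut $U$ into pieces as follows. The piece $T^\circ$ is the image of $T$ under the homothety of ratio $\frac12$ about its barycentre. The piece $E_e$ is the union, over the one or two triangles $T$ containing $e$, of the trapezoid spanned by the middle thirds of $e$ and of the corresponding side of $T^\circ$. What remains consists of one disc $N_v$ at each vertex $v$. Set
$$U_1=\bigcup_vN_v\cup\bigcup_{e\in\mathsf S}E_e,\qquad U_2=\bigcup_TT^\circ\cup\bigcup_{e\notin\mathsf S}E_e.$$
Each $U_i$ is a union of discs glued, in the pattern of a tree, along pairwise disjoint boundary arcs, which we call gates. Moreover $U_2\cap\partial U$ is the middle third of $e_0$, and $\lambda=|U_2|/|U|\in[\frac14,\frac12]$. The common boundary $\gamma$ of $U_1$ and $U_2$ is an arc, whose normalized length in each triangle is $\simeq1$.

\smallskip\noindent{\bf Step 2: Each $U_i$ is a ribbon.}
In the normalized metric, the pieces with their gates belong to a finite list depending on $\theta$. For a member of the list with $d$ gates, choose a tree with degrees at most $3$ and with $d$ marked leaves. Cut its ribbon along the rungs of these leaves. Fix a PL homeomorphism from the resulting disc onto the piece that sends the $d$ cuts to the gates at constant speed. These maps glue into a PL homeomorphism from a ribbon onto $U_i$, which is $C$-bi-Lipschitz for the normalized metric.

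On a band whose image meets $T$, its Euclidean Jacobian is $\simeq|T|$, and is constant on the triangles of a triangulation taken from a finite list. Applying Lemma~\ref{transport} in each band, we make this Jacobian equal to a constant $a_e|U_i|$. Then $a_e\simeq|T|/|U|$ and $\int a\,ds=1$.

\smallskip\noindent{\bf Step 3: Conclusion.}
Both arcs $\phi(U_i\cap\partial U)$ have length $\simeq1$, by the assumption on $e_0$. By Lemma~\ref{round} we may thus assume that $P=[0,1]^2$, and that these arcs are the parts of $\partial P$ lying in $P_1=[\lambda,1]\times[0,1]$ and $P_2=[0,\lambda]\times[0,1]$ respectively. Map $\gamma$ onto $\{\lambda\}\times[0,1]$ with normalized speed proportional to $|T|/|U|$ in each $T$. Since $\sum_T|T|/|U|=1$, the factor of proportionality is $\simeq1$. Lemma~\ref{ribbon} now applies to both ribbons. It gives maps $U_i\to P_i$ with Jacobian $|P_i|/|U_i|=1/|U|$ and with bounded gradient in the normalized metric.
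\end{proof}

\subsection{Covering the preimage of a grid}\label{cover}

Let $f\in\Sob(\Omega_0;\R^2)$ with $J>0$ a.e., and let $f:X\to Y$ have degree one. We assume that
\begin{equation}\label{room}
B(x,2\dist(x,\partial X))\subset\Omega_0\qquad\text{for all }x\in X.
\end{equation}
In this subsection, preimages are taken in $X$.

Let $\delta$ be a power of $2$ and $\rho=\min\{10\delta,\dist(\cdot,\partial Y)\}$. Denote by $\mathcal T$ the barycentric subdivision of the Whitney triangulation of $\rho$. The \emph{cells} $P_i$ are the closed stars in $\mathcal T$ of the vertices of the Whitney triangulation. Their boundaries form a graph with three \emph{arcs} at each \emph{node}, and each arc consists of two segments. Two cells that meet share exactly one arc. Up to similarity there are finitely many local configurations. In particular, $\diam P_i\simeq\rho$ on $P_i$, and $P_i$ is $C$-round after scaling.

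Fix a large absolute constant $A\ge40$. The constants $C$ below are absolute and do not depend on $A$. We are also given a compact set $Z\subset Y$ with $\dist(Z,\partial Y)\ge3A\delta$, a number $\Lambda\ge1$, and an integer $k\ge k_0(\Lambda)$, where $k_0(\Lambda)$ is sufficiently large. We assume that for every $z\in Z$ there is an orientation-preserving affine map $\ell_z$ such that
\begin{equation}\label{affine}
|D\ell_z^{\pm1}|\le\Lambda,\qquad E_z:=\ell_z^{-1}\big(\overline B(z,2A\delta)\big)\subset X,\qquad|f-\ell_z|\le\delta/k\ \text{ on }E_z.
\end{equation}
The preimage of $\overline B(z,(2A-1)\delta)$ is connected, meets $E_z$ and avoids $\partial E_z$. It is therefore contained in $E_z$.

\begin{prop}\label{grid}
There are a locally finite tiling of $X$ by polygons $U_i$, an orientation-preserving PL homeomorphism $g_0:X\to Y$ with $g_0(U_i)=P_i$, and a flux $q$ on $\mathcal T$, with the following properties. Here $\bar J$ denotes the function equal on each $U_i$ to the mean of $J$ over $U_i$.
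\begin{itemize}
\item[(i)] $|g_0-f|\le C\rho\circ f$.
\item[(ii)] $|Dg_0|\le C\mathcal M|Df|+C(\Lambda,k)\mathbf 1_{\bigcup_zE_z}$ a.e.
\item[(iii)] The measure $\mu=(g_0)_\#(\bar J\,dx)$ has a constant density in $[\frac12,2]$ on each $T\in\mathcal T$. Moreover $\mu(T)-|T|=\mdiv q(T)$ and $|q(T,T')|\le C|T|$.
\item[(iv)] Let $z\in Z$ and $B_z=B(z,A\delta/2)$. Then $|Dg_0-D\ell_z|\le C(\Lambda)/k$ on $g_0^{-1}(B_z)$, and $|q|\le C(\Lambda)\delta^2/k$ for the triangles that meet $B_z$.
\item[(v)] If moreover $\ell_z=\id$ and $|f-\id|\le\eta\delta$ on $E_z$, with $0\le\eta<1/(24k)$, then $g_0=\id$ on $B_z$, and $|q|\le C\eta\delta^2$ for these triangles.
\end{itemize}
\end{prop}

\begin{proof}
Let $\kappa>0$ be a small absolute constant.

\smallskip\noindent{\bf Step 1: A mesh adapted to $f$.}
Let $r(x)$ be the supremum of the radii $r$ such that
$$B(x,r)\subset X\qquad\text{and}\qquad\diam f(B(x,r))\le\kappa\inf_{B(x,r)}\rho\circ f.$$
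This property passes to smaller balls, so $r$ is $1$-Lipschitz, and it is positive. Since $f$ is proper, $\overline B(x,r(x))\subset X$. By maximality, $\diam f(B(x,r(x)))\ge\kappa\rho(f(x))/2$. Then~\eqref{osc} and~\eqref{room} give
\begin{equation}\label{max}
\rho(f(x))/r(x)\le C\,\mathcal M|Df|(x).
\end{equation}
Each Whitney square $Q$ of $r$ satisfies $\diam f(Q)\le\kappa\rho\circ f$ on $Q$. By~\eqref{affine}, those whose image comes within $(A+10)\delta$ of $Z$ have sides between $\delta/C(\Lambda)$ and $C(\Lambda)\delta$.

Near $Z$, the vertices $v$ of $\mathcal T$ lie in $\frac\delta{12}\Z^2$. For each of them, pick a point of $f^{-1}(v)$ and let $\hat v$ be a nearest point of $\frac\delta{12k}\Z^2$. Let $\hat g$ be the simplicial map $v\mapsto\hat v$, defined on the triangles within $(A+10)\delta$ of $Z$. On the triangles within this distance of a given $z\in Z$, \eqref{affine} yields
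\begin{equation}\label{hat}
|D\hat g-D\ell_z^{-1}|\le C(\Lambda)/k,\qquad|f\circ\hat g-\id|\le C(\Lambda)\delta/k\le\kappa\delta.
\end{equation}
So $\hat g$ is injective on the triangles within $(A+5)\delta$ of $Z$. In the situation of (v), $\hat v=v$ near $z$.

Call an arc $e$ \emph{straight} if it lies at distance at most $A\delta$ from $Z$. In each Whitney square of $r$ that meets a segment of such a $\hat g(e)$, draw the whole line that carries the segment, and mark the ends of the segment. The squares are now cut into convex faces. Triangulate each face by joining its centroid to all the vertices and marked points on its boundary. We call the result the \emph{mesh}.

Away from the modified squares and their neighbours, the mesh is the Whitney triangulation of $r$. Near them, the squares are dyadic of size comparable to $\delta$, and the segments have bounded length and their ends in $\frac\delta{12k}\Z^2$. Up to translation and scaling by $\delta$, there are only finitely many configurations, depending on $\Lambda$ and $k$. The mesh is thus $\theta(\Lambda,k)$-regular there, with edges longer than $\delta/C(\Lambda,k)$.

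\smallskip\noindent{\bf Step 2: Curves that do not cross.}
If a node $v$ is not an end of a straight arc, let $\hat v$ be instead a vertex of a mesh triangle that meets $f^{-1}(v)$. For each arc $e$, with ends $v$ and $w$, we choose a simple path $\gamma_e$ of mesh edges from $\hat v$ to $\hat w$, whose image under $f$ stays within $C\kappa\rho$ of $e$. If $e$ is straight we take $\gamma_e=\hat g(e)$. Otherwise, the preimage of the closed $C\kappa\rho$-neighbourhood of $e$ is connected and contains $\hat v$ and $\hat w$. We find $\gamma_e$ among the edges of the triangles that meet this preimage.

Two of these paths can only meet if their arcs share a node $v$, and then only in a set $f^{-1}(\overline B(v,C\kappa\rho(v)))$, which we may assume to contain $\hat v$. Let $O_v$ be the union of the mesh triangles that meet this set. It is connected and contains the set in its interior. For $\kappa$ small, the $O_v$ are pairwise disjoint, and $\gamma_e$ meets only $O_v$ and $O_w$.

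Replace $\gamma_e$ by a minimal subpath from $O_v$ to $O_w$. These subpaths end on the boundaries of the $O_v$, so they are pairwise disjoint. Join the three ends that lie in $O_v$ by a minimal tree of edges of $O_v$. If all three arcs at $v$ are straight, join them instead by the discarded initial parts of the three paths, which meet only at $\hat v$. In either case this creates exactly one point of degree three.

We have built a graph of mesh edges that is isomorphic to the graph of arcs. The path $\hat e$ that corresponds to $e$ has its image within $C\kappa\rho$ of $e$, and the branch point that corresponds to $v$ has its image within $C\kappa\rho$ of $v$.

\smallskip\noindent{\bf Step 3: The tiling.}
Let $U_i$ be the polygon bounded by the cycle that corresponds to $\partial P_i$. Let $P_i^\pm$ be the dilates of $P_i$ about its centre with ratios $1\pm C\kappa$. The map $f|_{\partial U_i}$ is homotopic, within $\operatorname{int}P_i^+\setminus P_i^-$, to any homeomorphism $\partial U_i\to\partial P_i$ that matches the arcs. We claim that
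\begin{equation}\label{sandwich}
f^{-1}(P_i^-)\subset U_i\subset f^{-1}(P_i^+).
\end{equation}

The set $f^{-1}(Y\setminus P_i^+)$ is connected and misses $\partial U_i$. It has points outside $U_i$, for instance just beyond the point of the compact set $f^{-1}(P_i^+)$ that is farthest from the origin. So it misses $U_i$. Then $U_i\cap X=U_i\cap f^{-1}(P_i^+)$ is nonempty, open and closed in $U_i$, which proves the second inclusion. By the homotopy, $\deg(f,\operatorname{int}U_i,\cdot)=\pm1$ on $P_i^-$. So the connected set $f^{-1}(P_i^-)$, which misses $\partial U_i$, meets $U_i$, and the first inclusion follows. By~\eqref{degree} the degree is $+1$, so the homeomorphisms that match the arcs preserve the orientation.

An arc not contained in $\partial P_i$ has a node away from $P_i^+$. By~\eqref{sandwich}, its path does not enter the interior of $U_i$. The interiors of the $U_i$ are thus distinct faces of the graph. Every path borders two of them, so $\bigcup U_i$ is open. It is closed in $X$ because the family is locally finite by~\eqref{sandwich}. As $X$ is connected, the $U_i$ tile $X$.

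\smallskip\noindent{\bf Step 4: The map $g_0$.}
Call a cell \emph{good} if it lies at distance at most $(A-5)\delta$ from $Z$. All the arcs at its nodes are straight, so $U_i=\hat g(P_i)$. We set $g_0=\hat g^{-1}$ on $U_i$.

Let $e=P_i\cap P_j$ be an arc that lies on no good cell. Give each mesh edge of $\hat e$ the weight $|T|/|U_i|+|T'|/|U_j|$, where $T\subset U_i$ and $T'\subset U_j$ are the triangles that contain it. Add $1$ to one of these weights. The total weight is between $1$ and $7$. Define $g_0:\hat e\to e$ by sending the edges, in order and at constant speed, onto subarcs whose lengths are proportional to their weights.

On the cells that are not good, extend $g_0$ by Proposition~\ref{extension}, after scaling the target. If $\dist(P_i,Z)>(A+5)\delta$, then $U_i$ contains only Whitney triangles, and the proposition applies with absolute constants. We get $|Dg_0|\le C\rho(f(x))/r(x)\le C\mathcal M|Df|(x)$ by~\eqref{max}. Otherwise $U_i$ lies in some $E_z$, and all its mesh edges and their images are longer than $\delta/C(\Lambda,k)$. The proposition then gives $|Dg_0|\le C(\Lambda,k)$. Together with~\eqref{hat} and~\eqref{sandwich}, this proves (i), (ii), and the statements on $g_0$ in (iv) and (v).

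\smallskip\noindent{\bf Step 5: The flux.}
By~\eqref{degree} and~\eqref{sandwich}, $\mu(P_i)=\int_{U_i}J$ lies between $|P_i^-|$ and $|P_i^+|$. The density of $\mu$ is constant on $P_i$ if this cell is not good. On a good cell it is proportional to $\det D\hat g$, which is constant up to a factor $1+C(\Lambda)/k$. Set
$$q_{ij}=\int_{U_i\cap f^{-1}(P_j)}J-\int_{U_j\cap f^{-1}(P_i)}J.$$
This vanishes unless the two cells are adjacent, and
$$\sum_jq_{ij}=\mu(P_i)-|P_i|,\qquad|q_{ij}|\le|P_i^+\setminus P_i|+|P_j^+\setminus P_j|.$$
Send $q_{ij}$ across one edge of the common arc. Inside each cell, which has a bounded number of triangles, complete the flux along a spanning tree so that $\mdiv q(T)=\mu(T)-|T|$. This proves (iii).

For a good cell, Step 3 holds with $\kappa$ replaced by $\delta^{-1}\sup_{P_i}|f\circ\hat g-\id|$. This quantity is at most $C(\Lambda)/k$ in general. In the situation of (v) it is at most $\eta$, and $\det D\hat g=1$. The bounds on $q$ in (iv) and (v) follow.
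\end{proof}

By (iii), Lemma~\ref{transport} applies with absolute constants to $\mu$ and the Lebesgue measure. With the resulting $\Psi$, the map $g=\Psi\circ g_0$ still satisfies (i) and (ii), and
\begin{equation}\label{jac}
\det Dg=\bar J.
\end{equation}
We take $A$ so large that, near $Z$, the displacement in (i) and the range of the sum in~\eqref{small} are much smaller than $A\delta$.

\subsection{Connections between Sobolev maps and test functions}\label{connect}

The first statement replaces the convex combination of the classical proof. The constant $C_F$ depends on $F$, $p$ and $h$, but not on the width of the frame.

\begin{prop}\label{glue}
Let $V(F)<\infty$, let $w\le1/32$ be a power of $2$, and let $R=Q_1\setminus\overline Q_{1-10w}$. There is $\eta_0=\eta_0(F,w)>0$ with the following property. If $f\in\Sob(Q_1;\R^2)$ satisfies $\int V(Df)<\infty$ and $|f(x)-Fx|\le\eta_0$ on $Q_1$, then there is a continuous $\tilde f\in\Sob(Q_1;\R^2)$ such that
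\begin{itemize}
\item[(i)] $\tilde f=f$ outside a compact subset of $R$, and $|\tilde f-f|\le C_F$;
\item[(ii)] $\tilde f(x)=Fx$ on $\partial Q_{1-5w}$;
\item[(iii)] $\int_RV(D\tilde f)\le C_F\int_RV(Df)$.
\end{itemize}
\end{prop}

\begin{proof}
Replacing $f$ by $F^{-1}f$ and $h$ by $t\mapsto h(t\det F)$, we may assume $F=\Id$. Take
$$\Omega_0=R,\qquad Y=Q_{1-4w}\setminus\overline Q_{1-6w},\qquad X=f^{-1}(Y),\qquad Z=\partial Q_{1-5w}.$$
Let $\delta$ be the largest power of $2$ below $w/(3A)$, and let $\Lambda=2$, $k=k_0(2)$, $\ell_z=\id$ and $\eta_0=\eta\delta$. If $\eta$ is small, then $f:X\to Y$ has degree one, and \eqref{room}, \eqref{affine} and the hypothesis of Proposition~\ref{grid}(v) hold. Thus $g_0=\id$ near $Z$, which is a union of edges of $\mathcal T$.

We modify the flux so that it vanishes across $Z$. On each side of $Z$, the triangles that touch $Z$ form an edge-connected family with at most $C/\delta$ members. Delete the flux across $Z$. Then collect the resulting defects, along a spanning tree of each family, in one inner triangle $T^-$ and one outer triangle $T^+$. This changes $q$ by at most $C\eta\delta$. Let $\Theta$ be the total outward flux through $Z$ before the change, so that $|\Theta|\le C\eta\delta$. The new flux corresponds to the measure $\mu'$ obtained from $\mu$ by removing the mass $\Theta$ from $T^-$ and adding it to $T^+$.

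If $\eta\le\delta/C$, Lemma~\ref{transport} applies to $\mu'$ and the Lebesgue measure with absolute constants, and $\Psi$ fixes $Z$. The map $g=\Psi\circ g_0$ is the identity on $Z$. It satisfies~\eqref{jac} except on $T^\pm$, where $\det Dg\in[\frac14,4]$.

In case (I) there is no exception, because $\Theta=0$. Indeed, let $Y^-=Y\cap Q_{1-5w}$. Since $\sum|q|\le C|Y|<\infty$, we may sum $\mdiv q$ over $Y^-$, and we obtain
$$\Theta=\mu(Y^-)-|Y^-|=|X\cap Q_{1-5w}|-|Y^-|=|Q_{1-6w}|-|f^{-1}(\overline Q_{1-6w})|.$$
This is zero by~\eqref{degree}.

By Proposition~\ref{grid}(ii), the maximal theorem and Jensen's inequality on each $U_i$,
$$\int_X|Dg|^p\le C\int_R(1+|Df|^p),\qquad\int_Xh(\det Dg)\le\int_Xh(J)+C_F|X|.$$
By Proposition~\ref{grid}(i), $g-f$ is continuous and tends to $0$ at $\partial X$. So $g-f\in\Sob_0(X;\R^2)$, and we take $\tilde f=g$ on $X$ and $\tilde f=f$ elsewhere.
\end{proof}

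For an open square $S$, let $\mathscr D(S)$ be the set of smooth diffeomorphisms of $S$ that equal the identity outside a compact subset. In case (I) we also require that they have Jacobian $1$. The next statement is of the kind studied in~\cite{IKO,HP,H}, and its last step adapts the smoothing of~\cite{MCP}. We need it only because quasiconvexity is tested with smooth maps.

\begin{prop}\label{smooth}
Let $V(F)<\infty$, and let $f\in\Sob(S;\R^2)$ satisfy $\int_SV(Df)<\infty$ and $f(x)=Fx$ outside a compact subset of $S$. Then there are $\phi_j\in\mathscr D(S)$ such that $FD\phi_j\to Df$ a.e.\ and $V(FD\phi_j)\to V(Df)$ in $\mathrm L^1(S)$.
\end{prop}

\begin{proof}
As before we may assume $F=\Id$. Extend $f$ by the identity.

\smallskip\noindent{\bf Step 1: PL maps.}
Let $X=Y$ be an open square containing $\overline S$, and let $\Omega_0$ be a much larger square. Then $f:X\to Y$ has degree one. By Egorov's theorem there is a compact $K\subset X$, with $|X\setminus K|$ as small as we like, on which $f$ is uniformly differentiable and $|Df|,|(Df)^{-1}|\le\Lambda$ for some $\Lambda$. We may assume that $K$ contains a neighbourhood of $\partial S$.

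Put $Z=f(K)$. For $z\in Z$, let $\ell_z$ be the tangent map of $f$ at the point of $K$ mapped to $z$. This point is unique, being isolated in the connected fibre. For any given $k$, \eqref{affine} holds when $\delta$ is small. Let $g$ be the map in~\eqref{jac}. By Proposition~\ref{grid}(v) with $\eta=0$, we have $g=\id$ near $\partial S$. So $g|_S$ is a finitely PL homeomorphism of $S$.

On $K$, Proposition~\ref{grid}(iv) and~\eqref{small} give $|Dg|\le C(\Lambda)$ and $\int_K|Dg-Df|\le C(\Lambda)|Y|/k$. The set $\bigcup E_z$ lies within $2A\Lambda\delta$ of $K$, so $|\bigcup E_z\setminus K|\to0$ as $\delta\to0$. By Proposition~\ref{grid}(ii),
$$\limsup_{\delta\to0}\int_S|Dg-Df|^p\le\frac{C(\Lambda,p)|Y|}k+C(p)\int_{X\setminus K}(\mathcal M|Df|)^p.$$
Choosing first $K$, then $k$, then $\delta$, we obtain a sequence $g_j$ with $Dg_j\to Df$ in $\mathrm L^p(S)$ and a.e. On the polygons $U_i$ that meet $\partial S$ we have $J=\bar J=1$. So Jensen's inequality gives $\int_Sh(\det Dg_j)\le\int_Sh(J)$. As $h\ge0$, Scheff\'e's lemma yields $V(Dg_j)\to V(Df)$ in $\mathrm L^1(S)$.

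\smallskip\noindent{\bf Step 2: Smoothing.}
Fix $g=g_j$. In coordinates where a given edge lies on the first axis, near that edge,
$$g(x)=y_0+x_1u+x_2v+x_2^+v'.$$
Replace $x_2^+$ by $\eps\zeta(x_2/\eps)$, where $\zeta$ is smooth and $\zeta(t)=t^+$ for $|t|\ge1$. In case (C), take $0\le\zeta'\le1$, so that the new Jacobian lies between the two old ones. In case (I), $v'$ is parallel to $u$ and the Jacobian remains $1$ for any $\zeta$; we take $\int(\zeta(t)-t^+)\,dt=0$. Outside discs of radius $C\eps$ around the vertices, these modifications occur in disjoint strips.

Near a vertex $z$, the modified map has the form $g(z)+\eps G((x-z)/\eps)$. Here $G$ is an orientation-preserving smooth embedding of the exterior of a disc, and it does not depend on $\eps$. After enlarging the disc, extend $G$ to a diffeomorphism of the plane by the smooth Schoenflies theorem. In case (I), the condition on $\zeta$ ensures that the image of a large circle encloses the same area as the circle. By Moser's theorem~\cite{Mos} with compact support, the extension can then be taken with Jacobian $1$. Nothing is changed where $g$ is affine.

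The result is a local diffeomorphism equal to the identity near $\partial S$, hence an element of $\mathscr D(S)$. It differs from $g$ on a set of measure $O(\eps)$, and its gradient stays in a compact subset of $\{V<\infty\}$ that does not depend on $\eps$. A diagonal argument concludes the proof.
\end{proof}

\subsection{The formula}\label{formula}

It costs nothing more to treat periodic materials. Let $W(y,F)\ge0$ be measurable and $\Z^2$-periodic in $y$, continuous in $F$ on $\{V<\infty\}$, and let it satisfy~\eqref{growth} for all $y$. Define $I_\eps(f)=\int_\Omega W(x/\eps,Df)\,dx$ and
$$\Wh(F)=\inf_{n\ge1}\ \inf_{\phi\in\mathscr D((0,n)^2)}\ \frac1{n^2}\int_{(0,n)^2}W(y,FD\phi)\,dy$$
if $V(F)<\infty$, and $\Wh(F)=+\infty$ otherwise. The function $\Wh$ is upper semicontinuous on $\{V<\infty\}$, hence Borel. It satisfies~\eqref{growth}: take $\phi=\id$ for the upper bound, and use Jensen's inequality for the lower bound, since $D\phi$ and $\det D\phi$ have means $\Id$ and $1$.

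\begin{thm}\label{hom}
Let $\eps_j\to0$ and $f\in\Sob(\Omega;\R^2)$.
\begin{itemize}
\item[(i)] If $f_j\rightharpoonup f$ in $\Sob$, then $\liminf_jI_{\eps_j}(f_j)\ge\int_\Omega\Wh(Df)\,dx$.
\item[(ii)] There is a sequence $f_j\rightharpoonup f$, with $f_j=f$ near $\partial\Omega$, such that $I_{\eps_j}(f_j)\to\int_\Omega\Wh(Df)\,dx$.
\end{itemize}
Moreover, $\Wh(F)$ is unchanged if $FD\phi$ is replaced in its definition by $F+D\varphi$, with $\varphi$ ranging over $\Sob_0((0,n)^2;\R^2)$.
\end{thm}

\begin{proof}
{\bf Step 1: The lower bound.}
We may assume that $I_{\eps_j}(f_j)$ converges to a finite limit. Then $\int V(Df_j)$ is bounded, and $f_j\to f$ locally uniformly by~\eqref{osc}. The Jacobians are nonnegative, so they converge weakly in $\mathrm L^1_{\rm loc}$ by~\cite{M90}. As $h$ is convex and lower semicontinuous, $\int V(Df)<\infty$. In particular $f$ is differentiable a.e.

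Up to a subsequence, the measures $W(x/\eps_j,Df_j)\,dx$ and $V(Df_j)\,dx$ converge weakly-$*$ to measures $\lambda$ and $\nu$. Let $x_0$ be a point where $f$ is differentiable, where $F=Df(x_0)$ satisfies $V(F)<\infty$, and where $\lambda$ and $\nu$ have finite densities $\lambda'$ and $\nu'$ with respect to squares. Almost every point has these properties, so it suffices to show that $\lambda'\ge\Wh(F)$.

Fix $w$ and $R$ as in Proposition~\ref{glue}. For $r$ small and then $j$ large, that proposition applies to
$$f_{j,r}(x)=\big(f_j(x_0+rx)-f(x_0)\big)/r.$$
Let $u_j$ be equal to $\tilde f_{j,r}$ on $Q_{1-5w}$ and to $x\mapsto Fx$ elsewhere. Let $S_j\supset Q_1$ be a square made of period cells of $x\mapsto W((x_0+rx)/\eps_j,\cdot)$, with $|S_j|\to4$. Apply Proposition~\ref{smooth} to $u_j$ on $S_j$. By~\eqref{growth} and the generalized dominated convergence theorem, the energies of the approximating maps converge to that of $u_j$. Hence
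\begin{align*}
|S_j|\,\Wh(F)&\le\int_{S_j}W\Big(\frac{x_0+rx}{\eps_j},Du_j\Big)dx\\
&\le\int_{Q_1}W\Big(\frac{x_0+rx}{\eps_j},Df_{j,r}\Big)dx+C_0C_F\int_RV(Df_{j,r})+C_0V(F)\,|S_j\setminus Q_{1-5w}|.
\end{align*}
Letting $j\to\infty$ and then $r\to0$, we obtain
$$4\Wh(F)\le4\lambda'+C_0\big(C_F\nu'+V(F)\big)|R|.$$
It remains to let $w\to0$.

\smallskip\noindent{\bf Step 2: The upper bound.}
If $\int\Wh(Df)=\infty$, take $f_j=f$. Otherwise $\int V(Df)<\infty$. Fix $\gamma>0$. Let $x_0$ be a point of differentiability of $f$ and a Lebesgue point of $V(Df)$ and $\Wh(Df)$, and put $F=Df(x_0)$. Choose $n$ and $\phi$ that realize $\Wh(F)$ up to $\gamma$. Choose $w$ such that $C_0C_FV(F)|R|\le\gamma$.

For every small $r$, Proposition~\ref{glue} applies to the rescaling of $f$ on $x_0+rQ_1$. Keep the resulting map on $x_0+r(Q_1\setminus Q_{1-5w})$, and use the tangent map of $f$ at $x_0$ inside. On each square of the grid $\eps_jn\Z^2$ contained in $x_0+rQ_{1-5w}$, compose the tangent map with a rescaled copy of $\phi$. If $r$ is small enough, the maps so obtained agree with $f$ near the boundary of $x_0+rQ_1$ and are within $\gamma$ of $f$. The upper limit of their energies on this square is at most
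$$\int_{x_0+rQ_1}\big(\Wh(Df)+3\gamma\big)\,dx.$$

By Vitali's theorem, finitely many disjoint closed squares of this kind cover $\Omega$ up to a set on which $\int V(Df)\le\gamma$. Modify $f$ in each of them. We obtain maps within $\gamma$ of $f$ whose energies have upper limit at most $\int_\Omega\Wh(Df)+(3|\Omega|+C_0)\gamma$. A diagonal argument as $\gamma\to0$ gives a sequence that converges to $f$ uniformly, hence weakly in $\Sob$ by~\eqref{growth}. Its energies converge by Step 1.

\smallskip\noindent{\bf Step 3: The test functions.}
Extend $\varphi\in\Sob_0((0,n)^2;\R^2)$ periodically, and apply (i) to $Fx+\eps_j\varphi(x/\eps_j)$. This gives $\Wh(F)\le n^{-2}\int W(y,F+D\varphi)\,dy$, which proves the last assertion.
\end{proof}

We come to the main result.

\begin{thm}\label{main}
Let $p\ge2$, and let $W:\R^{2\times2}\to[0,+\infty]$ satisfy~\eqref{growth}, with $h$ as in {\rm(C)} or {\rm(I)}, and be continuous on $\{V<\infty\}$. Then, for every $f\in\Sob(\Omega;\R^2)$,
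$$\overline I(f)=\int_\Omega QW(Df)\,dx,$$
and this value is attained along a sequence equal to $f$ near $\partial\Omega$. In particular, $I$ is sequentially weakly lower semicontinuous if and only if $W$ is quasiconvex.
\end{thm}

\begin{proof}
When $W$ does not depend on $y$, we have $I_\eps=I$, and by scaling one may take $n=1$ in the definition of $\Wh$. The test functions of $QW$ include the maps $F\phi(x)-Fx$ with $\phi\in\mathscr D((0,1)^2)$, and they belong to $\Sob_0$. So $QW=\Wh$ by the last assertion of Theorem~\ref{hom}, and the formula follows from (i) and (ii). If $W=QW$, then $I=\overline I$, so $I$ is lower semicontinuous. Conversely, if $I$ is lower semicontinuous then $I=\overline I$, and linear maps give $W=QW$.
\end{proof}

\section{The minimum problem on a bounded domain}\label{minimum}

Let $\Omega$ be a bounded connected Lipschitz domain, and let $\Gamma\subset\partial\Omega$ have positive length. Let $f_0\in\Sob(\Omega;\R^2)$ satisfy $I(f_0)<\infty$. Let $\mathcal L$ be a continuous linear form on $\Sob(\Omega;\R^2)$, which represents the applied loads. We set
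$$\mathscr A=\{f\in\Sob(\Omega;\R^2):\ f=f_0\text{ on }\Gamma\}.$$

\begin{cor}\label{exist}
Under the assumptions of Theorem~\ref{main},
$$\inf_{f\in\mathscr A}\big(I(f)-\mathcal L(f)\big)=\min_{f\in\mathscr A}\Big(\int_\Omega QW(Df)\,dx-\mathcal L(f)\Big).$$
If $W$ is quasiconvex, then $I-\mathcal L$ attains its minimum on $\mathscr A$, and on every sequentially weakly closed subset of $\mathscr A$ that contains $f_0$. Every minimizer satisfies $\det Df>0$ a.e.\ in case {\rm(C)}, and $\det Df=1$ a.e.\ in case {\rm(I)}.
\end{cor}

\begin{proof}
By~\eqref{growth} and Poincar\'e's inequality, a minimizing sequence for $I-\mathcal L$ has a subsequence that converges weakly to some $f\in\mathscr A$. By Theorem~\ref{main}, $\int QW(Df)-\mathcal L(f)$ is at most the infimum on the left. Conversely, the recovery sequences of Theorem~\ref{main} keep the boundary values, so this infimum is at most $\int QW(Dg)-\mathcal L(g)$ for every $g\in\mathscr A$. The second statement is the direct method, applied to the lower semicontinuous functional $I-\mathcal L$. The last one follows from the finiteness of the energy.
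\end{proof}

For $p>2$, the corollary applies in particular to the maps with $\det Df\ge0$ that satisfy the non-interpenetration condition $\int_\Omega\det Df\le|f(\Omega)|$ of Ciarlet and Ne\v cas, provided $f_0$ does, since this class is sequentially weakly closed~\cite{CN}.

\end{document}
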